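\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bbm}{\mathbf m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\px}{\partial_x}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Extended Schr\"odinger--Benjamin--Ono system]{Sharp global well-posedness for the extended Schr\"odinger--Benjamin--Ono system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the system
\[
i\partial_tu+\px^2u=uv+\beta|u|^2u,\qquad \partial_tv-\mathcal H\px^2v+\rho v\px v=\px(|u|^2),
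\]
with $\beta,\rho\in\R$, is globally well-posed in $H^{s+\frac12}(\R)\times H^s(\R)$ for every $s>-\frac12$ and for data of any size. When $\rho\ne0$ this range is optimal, since norm inflation occurs at $s=-\frac12$. Local well-posedness was previously known for $s\ge0$, and global well-posedness for $s=\frac12$ and small mass.

The proof combines an interaction Morawetz estimate for the Schr\"odinger equation with a rough potential and a stability theory for the forced Benjamin--Ono equation below $L^2$. We obtain the latter by extending G\'erard's explicit formula to complex potentials.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The extended Schr\"odinger--Benjamin--Ono system}
This paper concerns the initial value problem (IVP)
\begin{equation}\label{sbo}
\begin{cases}
i\partial_tu+\px^2u=uv+\beta|u|^2u,\qquad x,t\in\R,\\
\partial_tv-\mathcal H\px^2v+\rho v\px v=\px(|u|^2),\\
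u(x,0)=u_0(x),\quad v(x,0)=v_0(x).
\end{cases}
\end{equation}
Here $u$ is complex valued, $v$ is real valued, $\beta,\rho\in\R$, and $\mathcal H$ is the Hilbert transform, normalized so that $\mathcal H\px=|D|$. The system describes a short wave $u$ interacting with a long wave $v$. The case $\beta=\rho=0$ goes back to a two-fluid model of Funakoshi and Oikawa \cite{FO}. If $u=0$ and $\rho\ne0$, then $q=\frac\rho2v$ solves the Benjamin--Ono (BO) equation
\begin{equation}\label{BO}
\partial_tq=\px(|D|q-q^2).
\end{equation}
Smooth solutions of \eqref{sbo} conserve the mass $\|u\|_{L^2}^2$, a momentum and an energy. We shall only use the mass. In contrast with \eqref{BO}, the system is not known to be integrable. We work in the spaces
\[
\bH^s=H^{s+\frac12}(\R;\C)\times H^s(\R;\R),\qquad \|(u,v)\|_s=\|u\|_{H^{s+\frac12}}+\|v\|_{H^s}.
\]

\subsection{Well-posedness results}
For $\rho=0$ the problem is semilinear, and Pecher \cite{Pe} proved local well-posedness for $s>-\frac12$. See \cite{BOP,AMP,Dom} for other values of the dispersion coefficient. For $\rho\ne0$, the obstruction found in \cite{MST} rules out Picard iteration. Linares, Mendez and Pilod \cite{LMP} obtained local well-posedness in $\bH^s$ for $s>\frac54$ by means of modified energies. Dai and Forlano \cite{DF} reached $s\ge0$ with a gauge transform, and deduced global well-posedness in the energy space $\bH^{1/2}$ when $\|u_0\|_{L^2}$ is small. They also observed that ill-posedness for $s<-\frac12$ follows from \cite{BL}. They left two questions open: the range $-\frac12\le s<0$, and global existence for large mass.

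The BO equation itself is well-posed for $s>-\frac12$, by Killip, Laurens and Vi\c san \cite{KLV} on the line and by G\'erard, Kappeler and Topalov \cite{GKT} on the circle. The proof in \cite{KLV} uses commuting flows, which are not available for \eqref{sbo}.

We answer both questions. To state the result, set
\[
[f]=\sup_{x<y}\Big|\int_x^yf\Big|,\qquad \|f\|_{X^s}=\|f\|_{H^s}+[f],\qquad s>-\tfrac12.
\]

\begin{thm}\label{main}
Let $\beta,\rho\in\R$ and $s>-\frac12$. Every datum in $\bH^\infty$ generates a global smooth solution of \eqref{sbo}. For each $T>0$, the data-to-solution map has a unique continuous extension
\[
S:\bH^s\to C([-T,T]:\bH^s),
\]
and $S$ is bounded on bounded sets.

Moreover, if $-\frac12<s<0$, any two solutions with data of norm at most $R$ in $\bH^s$ satisfy
\begin{equation}\label{lip}
\sup_{|t|\le T}\big(\|u-\tilde u\|_{H^{s+\frac12}}+\|v-\tilde v\|_{X^s}\big)\le C_{T,R}\big(\|u_0-\tilde u_0\|_{H^{s+\frac12}}+\|v_0-\tilde v_0\|_{X^s}\big).
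\end{equation}
\end{thm}

\begin{thm}\label{ill}
Let $\rho\neq0$ and $t>0$. There are real Schwartz functions $v_{0,n}$ such that the solutions $(0,v_n)$ of \eqref{sbo} with data $(0,v_{0,n})$ satisfy
\[
\|v_{0,n}\|_{H^{-1/2}}\to0\qquad\text{and}\qquad\|v_n(t)\|_{H^{-1/2}}\to\infty .
\]
\end{thm}

Together with \cite{BL,DF}, these theorems show that for $\rho\ne0$ \emph{the IVP \eqref{sbo} is well-posed in $\bH^s$ if and only if $s>-\frac12$, and it is then globally well-posed}.

\begin{rem}
For $s\ge0$, $S$ produces distributional solutions, and by density they are those of \cite{DF}. For $s<0$ the term $v^2$ has no direct meaning, and solutions are understood as limits of smooth ones, as in \cite{KLV}. We make no claim about unconditional uniqueness, nor about the endpoint $s=-\frac12$ when $\rho=0$.
\end{rem}

Our strategy is to regard $v$ as a potential in the first equation and $\px|u|^2$ as a force in the second. We first show that a potential in $L^2_tH^s_x$ produces a force in $L^2_tH^s_x$. For free solutions this is the bilinear estimate of Ozawa and Tsutsumi \cite{OT}, and for rough potentials and $L^2$ data it was proved by Hadama \cite{Ha1,Ha2}. We need a version with derivatives which, for real potentials, is uniform in the length of the time interval. We prove it with the interaction identity of Planchon and Vega \cite{PV}, localized in frequency in the manner of Ifrim and Tataru \cite{IT}. A rescaling that preserves the mass makes the coupling weak. Combined with the BO conservation laws below $L^2$ \cite{Tal,KLV}, this gives a time step that does not shrink under iteration, in the spirit of \cite{CHT}.

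The main difficulty is to compare two solutions. We prove that the BO flow has bounded first and second differences in $X^s$ for $-\frac12<s<0$, which makes it stable under forcing. For $s\ge0$, Lipschitz dependence among data with the same low frequencies was known \cite{MP}. To go below $L^2$ we show that the operator in G\'erard's formula \cite{Ge} remains bounded for complex potentials, and then apply Cauchy's estimates. We remove the potential by a Toeplitz version of Tao's gauge \cite{Ta1}, one scale at a time as for wave maps \cite{Ta2}. The remainder is treated as a smooth perturbation in the sense of Kato \cite{Ka}.

The paper is organized as follows. Section 2 contains the estimates related to the Lax operator. In Section 3 we estimate solutions of each equation and their differences. Theorems \ref{main} and \ref{ill} are proved in Sections 4 and 5.

\subsection*{Notation}
\begin{itemize}
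\item We write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$ and $D=-i\px$. The projections on positive and negative frequencies are $\Pi$ and $\Pi_-$. We set $f_+=\Pi f$, $f_-=\Pi_-f$, $L^p_+=\Pi L^p$ and $H^r_+=\Pi H^r$. Elements of $L^2_+$ are identified with holomorphic functions on the upper half-plane $\C_+$. The Toeplitz operator with symbol $b$ is $T_bf=\Pi(bf)$.
\item We fix an even $\chi\in C_c^\infty([-2,2])$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and put $P_{\le\la}=\chi(D/\la)$. The indices $J,K,M,N\ge1$ are dyadic, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. \emph{Smooth} means $H^\infty$ in $x$.
\item Until the end of Section \ref{sec:lip} we fix $s\in(-\frac12,0)$ and an integer $k\ge2$, and write $\sigma=s+\frac12$ and $X=X^s$. Constants may depend on $s,k,\beta,\rho$. We use the standard inequalities
\begin{equation}\label{prod}
\|fg\|_{H^s}\lesssim\|f\|_{H^s}\|g\|_{H^{s+1}},\qquad \|fg\|_{H^s}\lesssim\|f\|_{L^2}\|g\|_{H^\sigma}.
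\end{equation}
\item Since $H^{s+1}\subset L^\infty$, we have
\begin{equation}\label{Xfacts}
\|\px g\|_X\lesssim\|g\|_{H^{s+1}},\qquad\|(1-P_1)f\|_X\lesssim\|f\|_{H^s}.
\end{equation}
Also $[P_{\le\la}f]\lesssim[f]$, and $[\,\cdot\,]$ is lower semicontinuous on $H^s$.
\end{itemize}

\section{Lax operator estimates}

\subsection{The explicit formula}
Let $\Phi_t$ be the flow of \eqref{BO} on real smooth functions. It is global and continuous in the $H^2$ topology \cite{Io}. On $L^2_+$ define
\[
L_q=D-T_q,\qquad \widehat{Gf}(\eta)=i\partial_\eta\hat f(\eta)\quad(\eta>0),\qquad I_+(f)=\hat f(0^+).
\]
For bounded $q$, the operator $G-2tL_q$ is closed on the domain $\{f\in L^2_+:e^{it\eta^2}\hat f\in H^1(0,\infty)\}$. Whenever its resolvent exists on $\C_+$, we put
\[
\Omega_{t,q}f(z)=\frac1{2\pi i}I_+\big((G-2tL_q-z)^{-1}f\big),\qquad z\in\C_+ .
\]
The next result is due to G\'erard \cite[Section 3]{Ge}; see also \cite[Section 4]{GGM}.

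\begin{lem}\label{ger}
Let $q$ be real and smooth, and $q(t)=\Phi_tq$. Let $U(t)$ be the unitary solution of $U'=i(T_{|D|q(t)}-T_{q(t)}^2)U$, $U(0)=I$. Then
\[
\Omega_{t,q}=U(t)e^{itL_q^2},\qquad L_{q(t)}\Omega_{t,q}=\Omega_{t,q}L_q,\qquad q(t)_+=\Omega_{t,q}q_+ .
\]
\end{lem}

Following \cite{KLV}, we use as coordinates the functions $(L_q+\kappa)^{-1}q_+$, $\kappa\ge1$, that is,
\begin{equation}\label{mser}
m_\kappa(q)=\sum_{n\ge0}\big((D+\kappa)^{-1}T_q\big)^n(D+\kappa)^{-1}q_+ .
\end{equation}
Let $\bbm(q)=(m_\kappa(q))_{\kappa\ge1}$ and $\mathcal K=L^2([1,\infty),\kappa^{2s+1}d\kappa;L^2_+)$.

\begin{lem}\label{coord}
On a small ball about $0$ in $H^s(\R;\C)$, the maps $m_1$ and $\bbm$ are bounded and holomorphic, with values in $H^{s+1}_+$ and $\mathcal K$ respectively. For real $q$ in this ball, $\|\bbm(q)\|_{\mathcal K}\sim\|q\|_{H^s}$. There is a bounded linear map $\ell:\mathcal K\to H^s_+$ such that
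\[
\mathcal M(q)=\ell\,\bbm(q)+\overline{\ell\,\bbm(\bar q)}
\]
is biholomorphic between two neighborhoods of $0$ in $H^s(\R;\C)$.
\end{lem}

\begin{proof}
Let $\|f\|_{H^r_\kappa}=\|(\kappa+|D|)^rf\|_{L^2}$. Rescaling \eqref{prod} gives $\|fg\|_{H^s_\kappa}\lesssim\kappa^{-\sigma}\|f\|_{H^s}\|g\|_{H^{s+1}_\kappa}$. Hence the $n$th term of \eqref{mser} has $H^{s+1}_\kappa$ norm at most $(C\kappa^{-\sigma}\|q\|_{H^s})^n\|q\|_{H^s}$. Its $L^2$ norm is at most $\kappa^{-s-1}$ times this. The terms with $n\geq1$ therefore sum to $O(\|q\|_{H^s}^2)$ in $\mathcal K$.

Since $\int_1^\infty\kappa^{2s+1}(\kappa+\eta)^{-2}d\kappa\sim(1+\eta)^{2s}$ for $\eta>0$, the linear map $f\mapsto((D+\kappa)^{-1}f)_\kappa$ from $H^s_+$ to $\mathcal K$ is bounded above and below. Let $\ell$ be a bounded left inverse. Then $\mathcal M(q)=q+O(\|q\|_{H^s}^2)$, and the inverse function theorem applies.
\end{proof}

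Let $q$ be real and smooth. As long as $\Phi_tq$ stays in this ball, Lemma \ref{ger} gives
\begin{equation}\label{mflow}
m_\kappa(\Phi_tq)=\Omega_{t,q}\,m_\kappa(q).
\end{equation}
Thus $m=m_1(q(t))$ solves $\partial_tm=i(T_{|D|q}-T_q^2+L_q^2)m$ with $q=q(t)$. Expanding $L_q^2$, we find
\begin{equation}\label{meq}
\partial_tm=-i\px^2m-2\px\Pi(q_-m)-2q_+\px m .
\end{equation}

\subsection{Complex potentials}
The following is the key estimate of the paper.

\begin{prop}\label{key}
There are $\delta_0,C>0$ with the following property. Let $0<t\le\frac12$, and let $q\in L^2(\R;\C)$ have compact Fourier support and satisfy $\|q\|_{H^s}\le\delta_0$ and $[\im q]\le1$. Then $G-2tL_q-z$ is invertible for all $z\in\C_+$, and
\[
\|\Omega_{t,q}\|_{L^2_+\to L^2_+}\le C .
\]
\end{prop}

For $\la\ge1$, let $q_\la=P_{\le\la}q$ and $Q_\la=e^{-|D|/\la}$. We first treat the low frequencies $q_1$, working on the whole line. If $W\in L^2(\R)$ and $(x-D)W\in L^2(\R)$, then $W$ and $\hat W$ are continuous, and we set
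\[
\|W\|_Y=\|W\|_{L^\infty}+\sup_{\la\ge1}\la^{-\frac12}\|Q_\la W\|_{L^2}+|\hat W(0)| .
\]
By interpolation,
\begin{equation}\label{Yp}
\|Q_\la W\|_{L^p}\le\la^{\frac1p}\|W\|_Y,\qquad 2\le p\le\infty .
\end{equation}

\begin{lem}\label{res}
Let $q$ be as in Proposition \ref{key}, with $\delta_0\le1$. For $z\in\C_+$, the operator $\cR=(x-D+q_1-z)^{-1}$ exists on $L^2(\R)$. It is bounded from $L^2$ to $L^2\cap Y$, locally uniformly in $z$. Moreover,
\begin{align}
\|\cR Q_\la h\|_Y&\lesssim\la^{\frac1p}\|h\|_{L^{p'}},\qquad \la\ge1,\ \ 2\le p<\infty,\label{R1}\\
\|\cR g\|_Y&\le\Lambda_g(\re z),\label{R2}
\end{align}
where $\Lambda_g$ does not depend on $\im z$ and $\|\Lambda_g\|_{L^2}\lesssim\|g\|_{L^2}$. The implicit constants are independent of $q$ and $z$.
\end{lem}

\begin{proof}
The operator $x-D$ is self-adjoint. Its resolvent $\cR_0=(x-D-z)^{-1}$ is given by
\begin{equation}\label{R0}
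\begin{split}
\cR_0g(x)&=i\int_x^\infty e^{-\frac i2(y^2-x^2)+iz(y-x)}g(y)\,dy,\\
\widehat{\cR_0g}(\eta)&=i\int_\eta^\infty e^{\frac i2(\zeta^2-\eta^2)+iz(\zeta-\eta)}\hat g(\zeta)\,d\zeta .
\end{split}
\end{equation}
Both kernels are bounded by $1$. By van der Corput's lemma, both integrals are also uniformly bounded when the input is a plane wave. Hence
\begin{equation}\label{fres}
\|\cR_0g\|_{L^\infty}+\|\widehat{\cR_0g}\|_{L^\infty}\lesssim\min(\|g\|_{L^1},\|\hat g\|_{L^1}).
\end{equation}

Let $\Theta(x)=\exp(-i\int_0^xq_1)$. Since $[\im q_1]\lesssim1$, the functions $\Theta^{\pm1}$ and their first derivatives are bounded, and $\cR=\Theta^{-1}\cR_0\Theta$. Multiplication by $\Theta^{\pm1}$ is bounded for the norm $\|\langle D/\la\rangle\cdot\|_{L^2}$, uniformly in $\la\ge1$. By duality the same holds for $\|\langle D/\la\rangle^{-1}\cdot\|_{L^2}$. Thus $W=\cR g$ satisfies
\[
\|Q_\la W\|_{L^2}\lesssim\|\langle D/\la\rangle^{-1}\cR_0\Theta g\|_{L^2}\lesssim\la^{\frac12}\|\widehat{\cR_0\Theta g}\|_{L^\infty}.
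\]
With $\omega(\eta)=e^{i\eta^2/2+iz\eta}$, the equation for $W$ reads $(\omega\hat W)'=-i\omega(\hat g-\widehat{q_1W})$. Multiply it by $\chi$ and integrate over $(0,\infty)$. This gives $|\hat W(0)|\lesssim\|Q_1W\|_{L^2}+|\int_0^\infty\chi\omega\hat g|$. Therefore
\begin{equation}\label{Ybound}
\|\cR g\|_Y\lesssim\|\cR_0\Theta g\|_{L^\infty}+\|\widehat{\cR_0\Theta g}\|_{L^\infty}+\Big|\int_0^\infty\chi\omega\hat g\,d\eta\Big| .
\end{equation}
Boundedness from $L^2$ to $Y$ follows from \eqref{R0} and the Cauchy--Schwarz inequality.

Next, \eqref{fres} and \eqref{Ybound} give $\|\cR Q_\la h\|_Y\lesssim\|h\|_{L^1}$. They also give $\|\cR Q_\la h\|_Y\lesssim\la^{1/2}\|h\|_{L^2}$, because $\|\widehat{\Theta Q_\la h}\|_{L^1}\lesssim\la^{1/2}\|\langle D/\la\rangle\Theta Q_\la h\|_{L^2}$. Splitting $h$ at the height $\la^{-1/p'}\|h\|_{L^{p'}}$ yields \eqref{R1}.

Finally, we use the Carleson--Hunt theorem \cite{Ca,Hu}: the operator
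\[
\mathcal Ch(\tau)=\sup_{a<b}\Big|\int_a^be^{i\tau y}h(y)\,dy\Big|
\]
is bounded on $L^2(\R)$. The damping factor produced by $\im z$ is an average of sharp cutoffs. So the three terms in \eqref{Ybound} are bounded by $\mathcal Ch(\re z)$, where $h$ is $e^{-iy^2/2}\Theta g$, $e^{iy^2/2}\widehat{\Theta g}$ and $\chi e^{iy^2/2}\hat g$ respectively. This proves \eqref{R2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\mu=\sqrt{2t}\le1$. A dilation conjugates $\Omega_{t,q}$ to $\Omega_{1/2,\,\mu q(\mu\cdot)}$, and $\mu q(\mu\cdot)$ satisfies the same hypotheses as $q$. We may thus take $t=\frac12$. Let $\mathcal D$ be the domain of $G-D$, with the graph norm, and set $A_\la=G-D+T_{q_\la}$. Fix $\la_*\ge1$ such that $q_{\la_*}=q$.

\emph{Step 1: conjugation.} Define $\phi_\la$ by $\hat\phi_\la(\xi)=i\la^{-2}\chi'(\xi/\la)\hat q(\xi)$, so that $\partial_\la q_\la=\px\phi_\la$. Both $q_\la$ and $\phi_\la$ have spectrum in $[-2\la,2\la]$, and
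\begin{equation}\label{sizes}
\|q_\la\|_{L^2}\lesssim\delta_0\la^{\frac12-\sigma},\qquad\|\phi_\la\|_{L^2}\lesssim\delta_0\la^{-\frac32-\sigma},\qquad\|\hat\phi_\la\|_{L^1}\lesssim\delta_0\la^{-1-\sigma}.
\end{equation}
If $w\in\mathcal D$, then on the whole line $(i\partial_\eta-\eta)\hat w$ is the Fourier transform of $(G-D)w$ plus $iI_+(w)$ times the Dirac mass at $0$. Convolving with $\hat\phi_\la$ shows that $T_{\phi_\la}$ is bounded on $\mathcal D$ and
\[
[G-D,T_{\phi_\la}]w=iT_{\px\phi_\la}w+\frac i{2\pi}I_+(w)\Pi\phi_\la .
\]
Let $E_\la$ solve $\partial_\la E_\la=iT_{\phi_\la}E_\la$ with $E_1=I$. It is an isomorphism of $\mathcal D$. By \eqref{sizes}, $E_\la^{\pm1}$ is uniformly bounded on $L^2_+$. When we differentiate $E_\la^{-1}A_\la E_\la$, the terms $T_{\px\phi_\la}$ cancel. Hence
\begin{equation}\label{conj}
E_{\la_*}^{-1}A_{\la_*}E_{\la_*}=A_1+\mathcal E,
\end{equation}
where
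\[
\mathcal Ew=\int_1^{\la_*}E_\la^{-1}\Big(i[T_{q_\la},T_{\phi_\la}]E_\la w-\frac1{2\pi}I_+(E_\la w)\Pi\phi_\la\Big)d\la .
\]

\emph{Step 2: the remainder is small.} Set $\mathcal FW=\Pi(q_1\Pi_-W)-\mathcal E\Pi W$. We claim that
\begin{equation}\label{small}
\|\cR\mathcal FW\|_Y\lesssim\delta_0\|W\|_Y,\qquad\|\mathcal FW\|_{L^2}\le C(q)\|W\|_Y .
\end{equation}
Take $p=4/\sigma$. For $\mu\le\la$, on $L^2_+$ we have
\[
Q_\la T_{\phi_\mu}=T_{e^{-D/\la}\phi_\mu}Q_\la,\qquad T_{\phi_\mu}Q_\la=Q_\la T_{e^{D/\la}\phi_\mu},
\]
and $\|e^{\pm D/\la}\phi_\mu\|_{L^\infty}\lesssim\delta_0\mu^{-1-\sigma}$. Inserting this in the Dyson series for $E_\la^{\pm1}$, we get
\begin{equation}\label{inter}
Q_\la E_\la=E_\la'Q_\la,\qquad E_\la^{-1}Q_\la=Q_\la E_\la'',
\end{equation}
where $E'_\la$ and $E''_\la$ are uniformly bounded on $L^2_+$, $L^p_+$ and $L^{p'}_+$. The multipliers $Z_\la=P_{\le2\la}e^{D/\la}$ are uniformly bounded on all Lebesgue spaces, and $Q_\la Z_\la=1$ at frequencies in $[0,2\la]$.

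Consider first the commutator
\[
\mathcal T_\la:=[T_{q_\la},T_{\phi_\la}]=\Pi\phi_\la\Pi_-q_\la\Pi-\Pi q_\la\Pi_-\phi_\la\Pi .
\]
Its input and output frequencies lie in $[0,2\la]$. Hence
\[
E_\la^{-1}\mathcal T_\la E_\la\Pi W=Q_\la E_\la''Z_\la\mathcal T_\la Z_\la E_\la'\Pi Q_\la W .
\]
By the inequalities of H\"older and Bernstein, $\|\mathcal T_\la\|_{L^p\to L^{p'}}\lesssim\la^{2/p}\|q_\la\|_{L^2}\|\phi_\la\|_{L^2}$. Now \eqref{Yp}, \eqref{R1} and \eqref{sizes} yield
\[
\|\cR E_\la^{-1}\mathcal T_\la E_\la\Pi W\|_Y\lesssim\delta_0^2\la^{\frac4p-1-2\sigma}\|W\|_Y=\delta_0^2\la^{-1-\sigma}\|W\|_Y .
\]

For the rank one term, note that $|I_+(T_{\phi_\mu}w)|\lesssim\|\phi_\mu\|_{L^2}\|Q_\mu w\|_{L^2}$. The equation for $E_\mu$ and \eqref{inter} then give
\begin{equation}\label{trace}
|I_+(E_\la\Pi W)|\lesssim|\hat W(0)|+\int_1^\la\|\phi_\mu\|_{L^2}\|Q_\mu W\|_{L^2}\,d\mu\lesssim\|W\|_Y .
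\end{equation}
Also $E_\la^{-1}\Pi\phi_\la=Q_\la E''_\la Z_\la\Pi\phi_\la$, so that $\|\cR E_\la^{-1}\Pi\phi_\la\|_Y\lesssim\la^{1/2}\|\phi_\la\|_{L^2}\lesssim\delta_0\la^{-1-\sigma}$.

Finally, $\Pi(q_1\Pi_-W)$ involves only frequencies in $[-2,2]$. It therefore equals $Q_1h$ with $\|h\|_{L^2}\lesssim\delta_0\|Q_1W\|_{L^2}$. Integrating in $\la$, we obtain the first bound in \eqref{small}. The second follows from the same formulas, since $Q_\la$ maps $L^{p'}$ to $L^2$ and $\la\le\la_*$.

\emph{Step 3: conclusion.} Let $f\in L^2_+$ and $g=E_{\la_*}^{-1}f$. If $\delta_0$ is small, then by \eqref{small} the series $W=\sum_{n\ge0}(\cR\mathcal F)^n\cR g$ converges in $Y$ and in $L^2$. Its sum satisfies
\[
(x-D+q_1-z)W=g+\mathcal FW,\qquad\|W\|_Y\le2\|\cR g\|_Y .
\]
Applying $\Pi$, we see that $w=\Pi W$ belongs to $\mathcal D$ and $(A_1+\mathcal E-z)w=g$. By \eqref{conj}, the map $f\mapsto E_{\la_*}w$ is a right inverse of $A_{\la_*}-z$. It is bounded on $L^2_+$, locally uniformly in $z\in\C_+$. The resolvent set of $A_{\la_*}$ is therefore both open and closed in $\C_+$. It contains $\{\im z>\|q\|_{L^\infty}\}$, and hence all of $\C_+$.

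By \eqref{trace} and \eqref{R2}, the holomorphic function $\Omega_{1/2,q}f$ satisfies $|\Omega_{1/2,q}f(z)|\lesssim\Lambda_g(\re z)$. The Paley--Wiener theorem shows that it belongs to $L^2_+$, with norm $\lesssim\|f\|_{L^2}$.
\end{proof}

\section{Estimates for the two equations}

In this section we study separately the equations
\begin{gather}
i\partial_tu+\px^2u=Vu,\label{LS}\\
\partial_tv=\px\big(|D|v-\tfrac\rho2v^2\big)+F,\label{FBO}
\end{gather}
where $V$ and $F$ are continuous in time and smooth, and $F$ is real. For $\rho\neq0$ we reduce \eqref{FBO} to the case $\rho=2$ by setting $q=\frac\rho2v$. For $\rho=0$, Propositions \ref{boap} and \ref{bodiff} below follow from Duhamel's formula. Indeed, $e^{t\px|D|}$ is unitary on every $H^r$, and by \eqref{Xfacts} $e^{t\px|D|}-1$ maps $H^s$ boundedly to $X$ for $|t|\le1$. We therefore take $\rho=2$ in the proofs.

\subsection{Estimates for solutions}

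\begin{prop}\label{schr}
There are $\delta_1\in(0,1)$ and $C_1\ge1$, independent of $T>0$, such that the following holds. Let $u,\tilde u$ be smooth solutions of \eqref{LS} on $[0,T]$ with complex potentials $V,\tilde V$. Assume that
\begin{equation}\label{adm}
\|V\|_{L^2_TH^s}+\|\im P_1V\|_{L^1_TL^\infty}\le\delta_1,
\end{equation}
and likewise for $\tilde V$. For $r\in\{s,k\}$ put
\[
b=\|u(0)\|_{H^\sigma},\qquad n_r=\|u(0)\|_{H^{r+\frac12}}+b\|V\|_{L^2_TH^r},
\]
and define $\tilde b,\tilde n_r$ in the same way. Then
\[
\|u\|_{L^\infty_TH^{r+\frac12}}\le C_1n_r,\qquad\|\px(u\bar{\tilde u})\|_{L^2_TH^r}\le C_1(n_r\tilde b+b\tilde n_r).
\]
\end{prop}

Observe that $n_s\le2b$.

\begin{proof}
\emph{Step 1: a product estimate.} Let
\[
\|h\|_\cB=\|h\|_{L^\infty_TL^1_x}+\sup_KK^{-\frac12}\|\px P_{\le K}h\|_{L^2_{T,x}} .
\]
Summing dyadic pieces gives $\|(1-P_{\le K})h\|_{L^2_{T,x}}\lesssim K^{-1/2}\|h\|_\cB$. The inequality $\|h\|_{L^4}^2\lesssim\|h\|_{L^1}\|\px h\|_{L^2}$ gives $\|P_{\le K}h\|_{L^4_{T,x}}\lesssim K^{1/4}\|h\|_\cB$. If $\Gamma=\int_{-\infty}^xg$ or $\Gamma=\int_x^\infty g$, then
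\[
\px P_{\le K}(h\Gamma)=\px P_{\le K}\big(\Gamma(1-P_{\le K})h\big)+P_{\le K}(\Gamma\px P_{\le K}h)\pm P_{\le K}(P_{\le K}h\cdot P_{\le4K}g).
\]
Consequently
\begin{equation}\label{Bprod}
\|\Gamma\|_{L^\infty_{T,x}}\le\|g\|_\cB,\qquad\|h\Gamma\|_\cB\lesssim\|h\|_\cB\|g\|_\cB .
\end{equation}

\emph{Step 2: frequency envelopes.} We may assume $b\tilde b\ne0$. Write $u_N=P_Nu$ and $V_N=P_NV$, and set
\[
\alpha_N=\|u_N(0)\|_{L^2}+\delta_1^{-1}bN^{-\frac12}\|V_N\|_{L^2_{T,x}},\qquad c_N=\sum_M\min\big(1,(M/N)^{k+1}\big)\alpha_M .
\]
Then $\alpha_N\le c_N$, and $c_M\lesssim c_N$ whenever $M\gtrsim N$. Schur's test gives
\begin{equation}\label{env}
\sum_Nc_N\lesssim\|N^\sigma c_N\|_{\ell^2}\lesssim b,\qquad\|N^{r+\frac12}c_N\|_{\ell^2}\lesssim\delta_1^{-1}n_r .
\end{equation}
Define $\tilde c_N$ in the same way. Let $\mathcal W$ be the set of all spatial translates of the functions $u_N/c_N$ and $\tilde u_N/\tilde c_N$, and put
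\[
A=\sup_{f,g\in\mathcal W}\|f\bar g\|_\cB .
\]
This is finite, because the solutions are smooth and the envelopes decay at most polynomially. We shall show that $A\lesssim1$.

\emph{Step 3: source terms.} Write $f^y=f(\cdot+y)$, $\mathcal L=i\partial_t+\px^2$ and $S_y[f]=\bar f\,\mathcal Lf^y-\overline{\mathcal Lf}\,f^y$. Suppose that $|\Gamma|\le\gamma$ and that $\|h\Gamma\|_\cB\le\gamma\|h\|_\cB$ for all $h$. We claim that, for $f\in\mathcal W$ and $t\le T$,
\begin{equation}\label{source}
\Big|\int_0^t\!\!\int S_y[f]\,\Gamma\,dx\,dt'\Big|\lesssim(1+|y|)\delta_1\gamma A .
\end{equation}
It suffices to take $f=u_N/c_N$, so that $\mathcal Lf=c_N^{-1}\sum_{J,M}P_N(V_Ju_M)$. A term of this sum vanishes unless $J\lesssim M\sim N$ or $J\sim\max(M,N)$. Write $P_Nh=\int p_N(y')h^{y'}dy'$, where $\int(1+|y'|)|p_N|\,dy'\lesssim1$. The contribution of $(J,M)$ is then an average of integrals of the form
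\[
\frac{c_M}{c_N}\iint V_J^{y''}h\,\Gamma\,dx\,dt',\qquad\|h\|_\cB\le A,
\]
and of similar integrals with $\bar V_J$ in place of $V_J$.

If $J\ge2$, an integration by parts bounds this by $Cc_N^{-1}c_MJ^{-1/2}\|V_J\|_{L^2_{T,x}}\gamma A$. The terms with $M\ll N$ have $J\sim N$, and
\[
\sum_{J\sim N}J^{-\frac12}\|V_J\|_{L^2_{T,x}}\sum_Mc_M\lesssim\delta_1\sum_{J\sim N}\alpha_J\lesssim\delta_1c_N .
\]
For the terms with $M\gtrsim N$ we have $c_M\lesssim c_N$, and each $J$ is paired with $O(1)$ values of $M$. They are summed using $\sum_JJ^{-1/2}\|V_J\|_{L^2_{T,x}}\lesssim\delta_1$.

If $J=1$, then $M\sim N$. The contribution of $\im V_1$ is at most $C\|\im V_1\|_{L^1_TL^\infty}\gamma A$. For $a=\re V_1$ we write
\[
P_N(au)=au_N+\sum_{M\sim N}\int p_N(y')(a^{y'}-a)u_M^{y'}\,dy' .
\]
Since $a$ is real, the first term contributes $(a^y-a)\bar ff^y$ to $S_y[f]$. Thus only differences of $a$ occur. An integration by parts gives
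\[
\Big|\iint(a^y-a)h\Gamma\Big|\le|y|\,\|a\|_{L^2_{T,x}}\|\px P_{\le2}(h\Gamma)\|_{L^2_{T,x}}\lesssim|y|\delta_1\gamma A,
\]
and the terms with $a^{y'}-a$ are estimated in the same way. This proves \eqref{source}.

\emph{Step 4: the interaction identity.} We have
\[
\partial_t(\bar ff^y)=i\px(\bar f\px f^y-f^y\px\bar f)-iS_y[f].
\]
Taking $y=0$ and $\Gamma=1$ in \eqref{source}, we get $\|f\|_{L^\infty_TL^2}^2\lesssim1+\delta_1A$ for $f\in\mathcal W$. For $f,g\in\mathcal W$ let
\[
\mathcal I_y(t)=\iint_{x'<x}(\bar ff^y)(x)\,(g\bar g^y)(x')\,dx'dx,
\]
so that $|\mathcal I_y|\lesssim(1+\delta_1A)^2$. Put $\Gamma_g=\int_{-\infty}^xg\bar g^y$ and $\Gamma_f=\int_x^\infty\bar ff^y$. Integration by parts yields
\[
\frac{d\mathcal I_y}{dt}=-2i\int\overline{(f\bar g)}\,\px(f\bar g)^y\,dx-i\int S_y[f]\Gamma_g\,dx+i\int\overline{S_y[g]}\,\Gamma_f\,dx .
\]
The first term on the right equals $\frac1\pi\int\xi e^{iy\xi}|\widehat{f\bar g}|^2d\xi$. Choose $w_K$ such that
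\[
\int w_K(y)e^{iy\xi}dy=K^{-1}\xi\,\chi(\xi/K)^2 ;
\]
then $\int(1+|y|)|w_K|\,dy\lesssim1$. Multiply the identity by $w_K(y)$ and integrate in $y$ and $t$. By \eqref{Bprod}, we may use \eqref{source} with $\gamma=CA$. We obtain
\[
K^{-1}\|\px P_{\le K}(f\bar g)\|_{L^2_{T,x}}^2\lesssim(1+\delta_1A)^2+\delta_1A^2 .
\]
Hence $A\lesssim1+\delta_1^{1/2}A$. Fixing $\delta_1$ small, we get $A\lesssim1$.

It follows that $\|u_N\|_{L^\infty_TL^2}\lesssim c_N$ and
\[
\|\px P_K(u\bar{\tilde u})\|_{L^2_{T,x}}\lesssim K^{\frac12}\sum_{\max(M,N)\gtrsim K}c_N\tilde c_M\lesssim K^{\frac12}\sum_{N\gtrsim K}(c_N\tilde b+b\tilde c_N).
\]
Since $r+\frac12>0$, the proposition follows from \eqref{env} and Schur's test.
\end{proof}

\begin{prop}\label{boap}
There are $\delta_2>0$ and $C_2\ge1$, independent of $T>0$, such that every smooth solution of \eqref{FBO} with $\|v(0)\|_{H^s}+\|F\|_{L^1_TH^s}\le\delta_2$ satisfies
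\[
\|v\|_{L^\infty_TH^r}\le C_2\big(\|v(0)\|_{H^r}+\|F\|_{L^1_TH^r}\big),\qquad r\in\{s,k\}.
\]
\end{prop}

\begin{proof}
By \eqref{mflow}, $\|\bbm(v)\|_{\mathcal K}$ is conserved by \eqref{BO}, so only $F$ contributes to its time derivative. Lemma \ref{coord} and Cauchy's estimates give $\frac d{dt}\|\bbm(v)\|_{\mathcal K}\lesssim\|F\|_{H^s}$ as long as $\|v\|_{H^s}$ is small. A continuity argument proves the case $r=s$.

The quantities $\|v\|_{L^2}$ and $\|L_v^kv_+\|_{L^2}$ are also conserved by \eqref{BO}, by Lemma \ref{ger}. The difference $L_v^kv_+-D^kv_+$ is a finite linear combination of terms
\[
\Pi\big(\px^{j_1}v\,\Pi(\px^{j_2}v\cdots\Pi\px^{j_n}v)\big),\qquad n\ge2,\quad\sum_{l}(j_l+1)=k+1 .
\]
With $\theta=\frac{j+1}{k+1}$, Sobolev embedding and interpolation give $\|\px^jf\|_{L^{2/\theta}}\lesssim\|f\|_{H^k}^\theta\|f\|_{H^s}^{1-\theta}$. By H\"older's inequality and the smallness of $\|v\|_{H^s}$, each of the terms above has $L^2$ norm $\lesssim\|v\|_{H^s}\|v\|_{H^k}$. Its derivative in the direction $F$ has $L^2$ norm $\lesssim\|F\|_{H^k}+\|F\|_{H^s}\|v\|_{H^k}$. Thus $y=\|v\|_{L^2}+\|L_v^kv_+\|_{L^2}$ satisfies
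\[
y\sim\|v\|_{H^k},\qquad y'\lesssim\|F\|_{H^k}+\|F\|_{H^s}\,y .
\]
Gronwall's inequality concludes the proof.
\end{proof}

\subsection{Estimates for differences}

\begin{prop}\label{schrdiff}
Let $T\le1$. Let $u,\tilde u$ be smooth solutions of \eqref{LS} whose data have $H^\sigma$ norm at most $B$, and whose potentials are real with $L^2_TH^s$ norm at most $\delta_1/2$. Then
\[
\|u-\tilde u\|_{L^\infty_TH^\sigma}+\big\||u|^2-|\tilde u|^2\big\|_{L^2_TH^{s+1}}\lesssim_B d:=\|u(0)-\tilde u(0)\|_{H^\sigma}+\|V-\tilde V\|_{L^2_TH^s}.
\]
\end{prop}

\begin{proof}
Assume $d>0$. For $\theta\in\C$, let $u_\theta$ solve \eqref{LS} with potential $V+\theta(\tilde V-V)$ and datum $u(0)+\theta(\tilde u(0)-u(0))$. The functions $u_\theta$ and $u_\theta\overline{u_{\bar\theta}}$ are entire in $\theta$. Since $T\le1$, there is $c>0$ such that \eqref{adm} holds whenever $\operatorname{dist}(\theta,[0,1])\le c/d$. On that set, Proposition \ref{schr} and the inequality $\|h\|_{H^{s+1}}\lesssim\|h\|_{L^1}+\|\px h\|_{H^s}$ bound the two functions in $L^\infty_TH^\sigma$ and $L^2_TH^{s+1}$ respectively. By Cauchy's estimates, their $\theta$-derivatives are $O_B(d)$ on $[0,1]$.
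\end{proof}

\begin{prop}\label{flow}
There is $\delta_3>0$ such that, for $0\le t\le\frac12$ and real smooth $q,a,b$,
\begin{align}
\|\Phi_t(q+a)-\Phi_t(q)\|_X&\lesssim\|a\|_X,\label{d1}\\
\|\Phi_t(q+a+b)-\Phi_t(q+a)-\Phi_t(q+b)+\Phi_t(q)\|_X&\lesssim\|a\|_X\|b\|_X,\label{d2}
\end{align}
provided that every argument of $\Phi_t$ has $H^s$ norm at most $\delta_3$.
\end{prop}

\begin{proof}
We may assume that $t>0$ and $a,b\in X$. By the continuity of $\Phi_t$ in $H^2$ and lower semicontinuity, we may also assume that $q,a,b$ have compact Fourier support.

\emph{Step 1: the $H^s$ norm.} Let $p$ be any convex combination of the arguments of $\Phi_t$. Let $p_\theta=p+\theta_1a+\theta_2b$, where $\theta$ lies in the polydisc
\[
|\theta_1|\,\|a\|_X<\delta_3,\qquad|\theta_2|\,\|b\|_X<\delta_3 .
\]
Then $\|p_\theta\|_{H^s}\le3\delta_3$ and $[\im p_\theta]\le2\delta_3$, so Proposition \ref{key} applies. For fixed $f$ and $z$, $\Omega_{t,p_\theta}f(z)$ is holomorphic in $\theta$. Since the operators $\Omega_{t,p_\theta}$ are uniformly bounded, they depend holomorphically on $\theta$. If $\delta_3$ is small, it follows from Lemma \ref{coord} that
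\[
\Psi_t(\theta)=\mathcal M^{-1}\Big(\ell\,\Omega_{t,p_\theta}\bbm(p_\theta)+\overline{\ell\,\Omega_{t,p_{\bar\theta}}\bbm(p_{\bar\theta})}\Big)
\]
is a holomorphic map into $H^s$, of size $O(\delta_3)$. For real $\theta$ it equals $\Phi_t(p_\theta)$, by \eqref{mflow} and Proposition \ref{boap} with $F=0$. Cauchy's estimates give
\[
\|\partial_{\theta_1}\Psi_t(0)\|_{H^s}\lesssim\|a\|_X,\qquad\|\partial_{\theta_1}\partial_{\theta_2}\Psi_t(0)\|_{H^s}\lesssim\|a\|_X\|b\|_X .
\]
Integrating over $p$ proves \eqref{d1} and \eqref{d2} with $H^s$ in place of $X$ on the left. The same argument bounds in $X$ the first and second differences of $\mathcal N\circ\Phi_t$, for any bounded holomorphic map $\mathcal N$ from a fixed ball about $0$ in $H^s$ to $X$.

\emph{Step 2: the primitive.} Let $q$ be real and smooth with small $H^s$ norm. Put $m=m_1(q)$ and $r=\Pi_-(q+qm)$, so that
\[
q(1+m)=(D+1)m+r .
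\]
Multiplying by $\bar m$ and subtracting the complex conjugate gives $q(\bar m-m)=D|m|^2+r\bar m-\bar rm$. Hence $\Pi_-(q\bar m-qm)=\Pi_-D|m|^2+r\bar m$. Adding the identity $q_+=(D+1)m-\Pi(qm)$ to its conjugate, we obtain
\[
P_1q=P_1(m+\bar m)+\mathcal N(q),\qquad\mathcal N(q)=P_1\big(D(m-\bar m)-\Pi_-D|m|^2-qm-r\bar m\big).
\]
By \eqref{meq}, along the BO flow we have $\partial_tP_1(m+\bar m)=\mathcal J(q)$, where
\[
\mathcal J(q)=2\re P_1\big(-i\px^2m-2\px\Pi(q_-m)-2q_+\px m\big).
\]
Therefore
\begin{equation}\label{prim}
\Phi_tq-q=(1-P_1)(\Phi_tq-q)+\mathcal N(\Phi_tq)-\mathcal N(q)+\int_0^t\mathcal J(\Phi_\tau q)\,d\tau .
\end{equation}

Extend $\mathcal N$ and $\mathcal J$ holomorphically to complex $q$, replacing each conjugated expression $\overline{h(q)}$ by $\overline{h(\bar q)}$. We check that they are bounded from a ball of $H^s$ to $X$. The terms that are exact derivatives are covered by \eqref{prod} and \eqref{Xfacts}. The terms $qm$ and $r\bar m$ are covered by
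\[
\|P_1(fg)\|_X\lesssim\|f\|_{H^s}\|g\|_{H^{s+1}} .
\]
This holds because $P_1\mathbf 1_{[x,y]}$ is bounded in $W^{1,\infty}$ uniformly in $x,y$, and $-s\le s+1\le1$. Finally, $P_1(q_+\px m)=P_1(P_{\le2}q_+\cdot P_{\le2}\px m)$ is bounded in $L^1\cap L^2$. Taking first and second differences in \eqref{prim}, and using Step 1 and \eqref{Xfacts}, we obtain the proposition.
\end{proof}

\begin{prop}\label{bodiff}
There is $\delta_4>0$ such that the following holds for $T\le\frac12$. Let $v,\tilde v$ be smooth solutions of \eqref{FBO} with $L^\infty_TH^s$ norms at most $\delta_4$. Assume that their forces $F,\tilde F$ belong to $\px C([0,T]:H^\infty)$. Then
\[
\|v-\tilde v\|_{L^\infty_TX}\lesssim\|v(0)-\tilde v(0)\|_X+\|F\|_{L^1_TX}\|v-\tilde v\|_{L^\infty_TX}+\|F-\tilde F\|_{L^1_TX}.
\]
\end{prop}

\begin{proof}
Take $\delta_4=\delta_3/2$. Fix $t\le T$, and put $h=t/n$, $t_j=jh$, $p_j=v(t_j)$ and $e_j=p_j-\Phi_h(p_{j-1})$. For $0\le\tau\le h$ we have $\|v(t_{j-1}+\tau)-\Phi_\tau(p_{j-1})\|_{H^2}=O(h)$. Subtracting the two equations and using \eqref{Xfacts}, we find
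\[
\Big\|e_j-\int_{t_{j-1}}^{t_j}F\,d\tau\Big\|_X=O(h^2),
\]
with a constant that depends on $v$ but not on $j$ or $n$. By the group property,
\[
v(t)-\Phi_t(v(0))=\sum_{j=1}^n\big(\Phi_{t-t_j}(p_j)-\Phi_{t-t_j}(p_j-e_j)\big).
\]
The same holds for $\tilde v$. Let $n$ be large. By \eqref{d2} and \eqref{d1}, the $j$th terms of the two sums differ in $X$ by at most
\[
C\|p_j-\tilde p_j\|_X\|e_j\|_X+C\|e_j-\tilde e_j\|_X .
\]
We sum in $j$, apply \eqref{d1} to the initial data, and let $n\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The system is invariant under $(u,v)(x,t)\mapsto(\bar u,v)(-x,-t)$, so we only consider positive times. For $0<\eps\le1$, the functions
\[
u_\eps(x,t)=\eps^{\frac12}u(\eps x,\eps^2t),\qquad v_\eps(x,t)=\eps v(\eps x,\eps^2t)
\]
solve \eqref{LS} and \eqref{FBO} with
\begin{equation}\label{VF}
V=\eps(v_\eps+\beta|u_\eps|^2),\qquad F=\eps\px|u_\eps|^2 .
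\end{equation}
At corresponding times,
\begin{equation}\label{scal}
\|u_\eps\|_{H^\sigma}\le\|u_0\|_{L^2}+\eps^\sigma\|u\|_{H^\sigma},\qquad\|v_\eps\|_{H^s}\le\eps^\sigma\|v\|_{H^s}.
\end{equation}

\subsection{Well-posedness for smooth initial data}
We use the following result from \cite[Sections 4.2 and 4.3]{LMP}.

\begin{thm}\label{smooth}
For $k\ge2$, the IVP \eqref{sbo} is locally well-posed in $\bH^k$, with continuous dependence on the data and an existence time depending only on their norm. A datum in $\bH^\infty$ has a unique maximal solution in $C([0,T^*):\bH^\infty)$. If $T^*<\infty$, then $\|(u,v)(t)\|_2\to\infty$ as $t\nearrow T^*$.
\end{thm}

\subsection{A priori estimates}

\begin{prop}\label{apriori}
Smooth solutions of \eqref{sbo} are global. If $\|(u_0,v_0)\|_s\le R$, then
\[
\sup_{0\le t\le T}\|(u,v)(t)\|_s\le C_{T,R},\qquad\sup_{0\le t\le T}\|(u,v)(t)\|_k\le C_{T,R}\|(u_0,v_0)\|_k .
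\]
\end{prop}

\begin{proof}
Let $B=R+1$. We say that $\eps$ is \emph{admissible at time $t_0$} if, at the rescaled time $\eps^{-2}t_0$,
\[
\|u_\eps\|_{H^\sigma}\le B,\qquad\|v_\eps\|_{H^s}\le\delta_2/2 .
\]
By \eqref{scal}, some $\eps_0=\eps_0(R)$ is admissible at time $0$.

Let $\eps$ be admissible at $t_0$. Let $I$ be a rescaled time interval that starts at $\eps^{-2}t_0$, lies within the lifespan, and has length at most $c\eps^{-2}$. The small constant $c$ will depend on $B$ but not on $\eps$. Suppose that on $I$
\begin{equation}\label{boot}
\|u_\eps\|_{H^\sigma}\le4C_1B,\qquad\|v_\eps\|_{H^s}\le2C_2\delta_2 .
\end{equation}
The potential $V$ in \eqref{VF} is real, and $\|V\|_{L^2_IH^s}\lesssim_Bc^{1/2}$ by \eqref{prod}. So Proposition \ref{schr} applies when $c$ is small, however long $I$ is. It gives $\|u_\eps\|_{L^\infty_IH^\sigma}\le2C_1B$ and
\[
\|F\|_{L^1_IH^s}\le c^{\frac12}\big\|\px|u_\eps|^2\big\|_{L^2_IH^s}\le4c^{\frac12}C_1B^2\le\delta_2/2 .
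\]
Proposition \ref{boap} then gives $\|v_\eps\|_{L^\infty_IH^s}\le C_2\delta_2$. We have improved \eqref{boot} by a factor of $2$. By continuity, \eqref{boot} holds on every such interval $I$.

Let $y=\sup_I\|(u_\eps,v_\eps)\|_k$, and let $y_0$ be the value of this norm at the left endpoint of $I$. The Gagliardo--Nirenberg inequality gives
\[
\||f|^2\|_{H^k}\lesssim\|f\|_{L^\infty}\|f\|_{H^k}\lesssim\|f\|_{L^2}\|f\|_{H^{k+\frac12}},
\]
so $\|V\|_{L^2_IH^k}\lesssim_Bc^{1/2}y$. Propositions \ref{schr} and \ref{boap} with $r=k$ yield $y\lesssim_By_0+c^{1/2}y$. Hence $y\lesssim_By_0$ if $c$ is small.

In the original variables this step has length $c$. By \eqref{boot}, \eqref{scal} and the conservation of mass, there is $\mu=\mu(B)\in(0,1)$ such that $\mu\eps$ is admissible at time $t_0+c$. We may thus iterate, with $\eps=\mu^j\eps_0$ at time $jc$. At most $1+T/c$ steps are needed. Undoing the scalings gives both estimates on $[0,T]\cap[0,T^*)$. Theorem \ref{smooth} then shows that $T^*=\infty$.
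\end{proof}

\subsection{Lipschitz bounds for the flow}\label{sec:lip}
We now prove \eqref{lip} for smooth solutions. By Proposition \ref{apriori}, both solutions are bounded in $\bH^s$ on $[0,T]$ by some $B=B(T,R)$. Rescale them with a single parameter $\eps=\eps(B)$, so small that the potentials in \eqref{VF} have norm at most $\delta_1/2$ in $H^s$, and that $v_\eps,\tilde v_\eps$ have norm at most $\delta_4$ in $H^s$. On a rescaled interval $I$ of length at most $\frac12$, let
\[
y=\sup_I\big(\|u_\eps-\tilde u_\eps\|_{H^\sigma}+\|v_\eps-\tilde v_\eps\|_X\big),
\]
and let $y_0$ be the value of the same quantity at the left endpoint. If $y_0<\infty$ then $y<\infty$, since the time increments of $v_\eps$ and $\tilde v_\eps$ are derivatives of smooth functions.

By \eqref{prod}, $\|V-\tilde V\|_{L^2_IH^s}\lesssim_B\eps y$. Proposition \ref{schrdiff} and \eqref{Xfacts} give
\[
\|u_\eps-\tilde u_\eps\|_{L^\infty_IH^\sigma}+\|F-\tilde F\|_{L^1_IX}\lesssim_By_0+\eps y .
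\]
Comparing $u_\eps$ with the zero solution, we also get $\|F\|_{L^1_IX}\lesssim_B\eps$. Proposition \ref{bodiff} now yields $y\lesssim_By_0+\eps y$, so that $y\lesssim_By_0$ for small $\eps$. Iterating over the $O(1+T\eps^{-2})$ intervals and undoing the scaling, we obtain \eqref{lip}.

\subsection{Existence, persistence and continuous dependence}
Let now $s>-\frac12$ be arbitrary. Choose $-\frac12<s_0<\min(s,0)$ and an integer $k>\max(s,1)$. We apply the preceding results at the levels $s_0$ and $k$, and follow the Bona--Smith method \cite{BS}.

For $\psi\in\bH^s$ with $\|\psi\|_s\le R$, let $U_N$ be the global smooth solution with datum $P_{\le N}\psi$. Put
\[
e_N(\psi)=N^{s-s_0}\|P_{2N}\psi\|_{s_0}+N^{s-k}\|P_{\le2N}\psi\|_k .
\]
Each $e_N$ is a seminorm and $\|e_N(\psi)\|_{\ell^2}\lesssim\|\psi\|_s$. Hence the tails of this sequence tend to zero uniformly on compact subsets of $\bH^s$.

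The data of $U_{2N}$ and $U_N$ differ by $P_{2N}\psi$, whose spectrum lies in $\{|\xi|\ge1\}$. On such functions the norms of $X^{s_0}$ and $H^{s_0}$ are comparable. By \eqref{lip} at the level $s_0$ and Proposition \ref{apriori},
\[
\|P_J(U_{2N}-U_N)\|_{L^\infty_T\bH^s}\lesssim_{T,R}\min\big((J/N)^{s-s_0},(N/J)^{k-s}\big)e_N(\psi).
\]
Schur's test gives, for $M>N$,
\[
\|U_M-U_N\|_{L^\infty_T\bH^s}^2\lesssim_{T,R}\sum_{K\ge N}e_K(\psi)^2 .
\]
Thus $U_N$ converges in $C([0,T]:\bH^s)$, uniformly for $\psi$ in compact sets. We call the limit $S\psi$. The last estimate and Proposition \ref{apriori} for $U_1$ show that $\|S\psi\|_{L^\infty_T\bH^s}\lesssim_{T,R}\|\psi\|_s$.

Each map $\psi\mapsto U_N$ is continuous, by Theorem \ref{smooth} and Proposition \ref{apriori}. Therefore $S$ is continuous. If $\psi$ is smooth, then \eqref{lip} at the level $s_0$ identifies $S\psi$ with the smooth solution. The extension is unique by density. Finally, when $s<0$, we apply \eqref{lip} to the regularized data and pass to the limit by lower semicontinuity. This completes the proof of Theorem \ref{main}.\qed

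\section{Proof of Theorem \ref{ill}}

It suffices to consider \eqref{BO}. As on the circle \cite{GKT}, the starting point is that $L_\varphi$ can have a negative eigenvalue although $\varphi$ is small in the critical norm.

Let $\hat f(\xi)=\xi^{-1}\mathbf 1_{[1,R]}(\xi)$ with $R$ large. Then $\langle Df,f\rangle\sim\log R$. For $1\le\xi\le R/2$,
\[
\widehat{|f|^2}(\xi)\ge\frac1{2\pi}\int_1^\xi\frac{d\eta}{\eta(\xi+\eta)}\ge\frac{\log\xi}{4\pi\xi},
\]
and so $\||f|^2\|_{\dot H^{1/2}}\gtrsim(\log R)^{3/2}$. Fix $n\ge1$. By duality, for $R$ large enough there is a real $\varphi$ with $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$ such that
\[
\|\varphi\|_{\dot H^{-1/2}}\le\frac1n,\qquad\int\varphi|f|^2\,dx>\langle Df,f\rangle .
\]
Since $T_\varphi$ is relatively compact with respect to $D$, the operator $L_\varphi$ has an eigenvalue $\la<0$.

We now use the following result of Gassot, G\'erard and Miller \cite[Section 4]{GGM}. If $\varphi$ is a real Schwartz function and $\la<0$ is an eigenvalue of $L_\varphi$, then there is $p\in\C_+$ such that
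\[
(\Phi_\tau\varphi)_+(z-2\la\tau)\to\frac i{z+p}\qquad\text{as }\tau\to+\infty,\quad\text{for every }z\in\C_+ .
\]
The $L^2$ norm is conserved. Hence $\Phi_\tau\varphi(\cdot-2\la\tau)$ converges weakly in $L^2$ to a soliton profile $\psi$, with $|\hat\psi(\xi)|=2\pi e^{-|\xi|\im p}$.

For $\mu\ge1$, the function $q^\mu(x,t)=\mu(\Phi_{\mu^2t}\varphi)(\mu x)$ solves \eqref{BO}, and
\[
\|q^\mu(t)\|_{H^{-1/2}}^2=\frac1{2\pi}\int\frac{|\widehat{\Phi_{\mu^2t}\varphi}(\xi)|^2}{(\mu^{-2}+\xi^2)^{1/2}}\,d\xi .
\]
In particular, $\|q^\mu(0)\|_{H^{-1/2}}\le1/n$. For $t>0$ and every $\eps>0$, weak lower semicontinuity gives
\[
\liminf_{\mu\to\infty}\|q^\mu(t)\|_{H^{-1/2}}^2\ge\frac1{2\pi}\int\frac{|\hat\psi(\xi)|^2}{(\eps^2+\xi^2)^{1/2}}\,d\xi .
\]
The right-hand side diverges as $\eps\to0$. We may therefore choose $\mu$ such that $\|q^\mu(t)\|_{H^{-1/2}}\ge n$, and take $v_{0,n}=\frac2\rho q^\mu(0)$.\qed

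\end{document}
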